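\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\ma}{\mathsf a}
\newcommand{\mb}{\mathsf b}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\lw}{\underline w}
\newcommand{\uw}{\overline w}

\title[Second-order smoothness of Arnold tongues]{A scaling inequality for automorphic measures and second-order smoothness of Arnold tongues}
\author{Claude}
\date{Autonomous unpublished manuscript}

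\begin{document}
\begin{abstract}
Irrational Arnold tongues are known to be $C^1$-smooth up to the critical line. We prove that in the Arnold family each of them has a second-order Taylor expansion there, with a remainder of order greater than two. The expansion is valid on both sides of the critical line and is uniform in the rotation number. It follows from a new estimate on the $(-1)$-measure of a circle map with cubic critical points. The same estimate shows that the universal scaling constants of cubic critical circle maps satisfy $\delta>\alpha^4$ for every periodic continued fraction. For the golden mean, $\delta\approx\alpha^{4.11}$.
\end{abstract}

\maketitle

\section{Introduction}
Let $f\colon\bbR/\bbZ\to\bbR/\bbZ$ be a smooth orientation-preserving homeomorphism with an irrational rotation number $\theta$. A probability measure $\mu$ is called \emph{automorphic with exponent $-1$}, or a \emph{$(-1)$-measure}, if
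\begin{equation}\label{eq-def}
\int\phi\,d\mu=\int (f'\phi)\circ f^{-1}\,d\mu
\end{equation}
for all continuous $\phi$. R.~Douady and J.-C.~Yoccoz \cite{DY} proved that a $C^2$ diffeomorphism has exactly one such measure, and used it to describe the tangent space to the set of maps with rotation number $\theta$. For maps with critical points, automorphic measures were studied by E.~de~Faria, P.~Guarino and B.~Nussenzveig \cite{FGN} for positive exponents, and by N.~Goncharuk and M.~Yampolsky \cite{GY23,GY24} for negative ones.

The motivation in \cite{GY23,GY24} comes from the Arnold family
$$f_{t,\eps}(x)=x+t-\frac{1+\eps}{2\pi}\sin2\pi x,\qquad \eps\ge-1 .$$
These maps are diffeomorphisms for $\eps<0$, have a cubic critical point on the \emph{critical line} $\eps=0$, and are not invertible for $\eps>0$. The \emph{Arnold $\theta$-tongue} $\mathcal T_\theta$ is the set of $(t,\eps)$ for which $\theta$ belongs to the rotation interval of $f_{t,\eps}$. For irrational $\theta$, its part in $\{\eps\le0\}$ is a graph over the $\eps$-axis. This graph is $C^1$ for $\eps<0$ by a theorem of L.~Slammert (see \cite{GY23}), and is analytic there if $\theta$ is a Herman number \cite{Ris}. It is $C^1$ at $\eps=0$ by \cite{GY23,GY24}.

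Higher smoothness at the critical line depends on the values of universal constants. If $\theta$ has a periodic continued fraction, then renormalization rescales the parameter $t$ by a factor $\delta$, the phase space by a factor $\alpha$, and the parameter $\eps$ by $\alpha^2$, see \cite{ORSS}. The expected smoothness of the tongue is therefore $\log\delta/\log\alpha^2$. For the golden mean this ratio is about $2.05$, and R.~de~la~Llave and A.~Luque \cite{LL} found numerically that the tongue has two derivatives at its tip and is only finitely smooth there. In \cite{GY23}, a lower bound on the smoothness in terms of such a ratio was proved for $\theta$ of bounded type. The ratio was shown to exceed $2$ for the golden mean, using the computer-assisted estimates of B.~Mestel \cite{Mes}, and also when most of the partial quotients of $\theta$ are large. To our knowledge, nothing beyond $C^1$ has been established for a general irrational number.

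Our main result has no arithmetic assumptions.

\begin{theorem}\label{th-main}
There exist $\gamma>2$ and $C,\eps_0>0$ with the following property. For every irrational $\theta$ there are real numbers $\tau_0,\tau_1,\tau_2$, with $|\tau_1|,|\tau_2|\le C$, such that
$$|t-\tau_0-\tau_1\eps-\tau_2\eps^2|\le C|\eps|^{\gamma}\qquad\text{for all }(t,\eps)\in\mathcal T_\theta\text{ with }|\eps|\le\eps_0 .$$
\end{theorem}

\begin{remark}
Smoothness is understood here in the sense of a Taylor expansion at $\eps=0$; we make no claim about second derivatives at other points. For $\eps>0$, the theorem shows that the two boundary curves of $\mathcal T_\theta$ agree to second order with each other and with the subcritical curve.
\end{remark}

Theorem~\ref{th-main} follows from an estimate on $(-1)$-measures. Let $p_n/q_n$ be the convergents of $\theta$, and let $I_n(c)$ be the closest return interval between $c$ and $f^{q_n}(c)$.

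\begin{theorem}\label{th-measure}
There is an absolute constant $\eta>0$ such that the following holds. Let $f$ be a $C^3$ multicritical circle map with an irrational rotation number, whose critical points $c_1,\dots,c_N$ are all cubic. Let $\mu$ be its $(-1)$-measure, and put $w_n=\mu(I_n(c_1))\,|I_n(c_1)|$. Then there are $C$ and $n_0$ such that
$$\frac{w_n}{w_m}\le C\prod_{i=1}^N\left(\frac{|I_n(c_i)|}{|I_m(c_i)|}\right)^{(4+\eta)/N}\qquad\text{for all }n\ge m\ge n_0 .$$
The same $C$ and $n_0$ serve for all maps $f+t$ with irrational rotation numbers.
\end{theorem}

For $N=1$ this gives $\mu([c_1-r,c_1+r])=O(r^{3+\eta})$. It also has the following meaning in the parameter space.

\begin{corollary}\label{cor-delta}
In Theorem~\ref{th-measure}, let $N=1$ and $c_1=0$. Define $t_n$ by the equation $(f+t_n)^{q_n}(0)=p_n$ for the lift of $f$. Then $|t_n|\le C|I_n(0)|^{4+\eta}$ for $n>n_0$.

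In particular, if the continued fraction of $\theta$ has period $k$, then the universal constants $\delta=\lim|t_n/t_{n+k}|$ and $\alpha=\lim|I_n(0)|/|I_{n+k}(0)|$ of analytic cubic maps \cite{dFdM,Yam} satisfy
$$\delta\ge\alpha^{4+\eta}.$$
\end{corollary}

Real bounds give this inequality with the exponent $3$. The exponent $4$ is within three percent of the best possible, since $\delta\approx2.8336$ and $\alpha\approx1.2886$ for the golden mean. A remark in the introduction of \cite{GY23} suggests that $\log\delta/\log\alpha^2<2$ for some periodic continued fractions. The corollary shows that this does not happen.

The proof of Theorem~\ref{th-measure} uses neither convergence of renormalization nor computer estimates. Relation \eqref{eq-def} says that $\mu$ is an invariant quadratic differential. We assign to such differentials an energy which is built from the Liouville measure $da\,db/(b-a)^2$ and is M\"obius invariant. Since $\mu$ is invariant, $f$ does not change its energy. On the other hand, up to a small error, the change is a sum of contributions of the critical points. In \S~\ref{sec-concave} we prove a concavity inequality which bounds each contribution from below by its value on a power law, plus a linear correction. In \S~\ref{sec-energy} we compute this value and obtain Theorem~\ref{th-measure}. In \S~\ref{sec-tongues} we trap $\mathcal T_\theta$ between holomorphic curves. These come from a quasiconformal surgery of a standard kind, see \cite{BF}; surgery was applied to the Arnold family in \cite{FG}.

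\section{Multicritical circle maps}\label{sec-multi}

\begin{definition}
A $C^3$ orientation-preserving circle homeomorphism $f$ is a \emph{multicritical map with cubic critical points} $c_1,\dots,c_N$ if $f'>0$ away from these points, and near each $c_i$ we have $f=f(c_i)+\psi_i^3$ for a $C^3$ diffeomorphism $\psi_i$.
\end{definition}

Let $f$ be such a map with an irrational rotation number. We use the same letter for a map and its lift. Below, $C$ and $c$ denote large and small positive constants, and $x\asymp y$ means $cy\le x\le Cy$. These constants are the same for all maps $f+t$.

Place one of the critical points at $0$, and write $I_n=I_n(0)$, $\ell_n=|I_n|$. The dynamical partition $\cP_n$ consists of the \emph{long} intervals $f^k(I_n)$, $0\le k<q_{n+1}$, and the \emph{short} intervals $f^k(I_{n+1})$, $0\le k<q_n$. No two short intervals are adjacent. The next estimates go back to M.~Herman and G.~\'Swi\k{a}tek \cite{Sw}; see \cite{dFdM,EdF,EdFG}.

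\begin{lemma}[{\bf Real bounds}]\label{lem-real}
There are $n_0$, $C$ and $\lambda<1$, common to all maps $f+t$ with irrational rotation numbers, such that $\ell_{n_0}\ge1/C$ and the following holds for $n\ge n_0$.
\begin{enumerate}
\item Adjacent intervals of $\cP_n$ have comparable lengths. If $\Delta'\in\cP_{n+k}$ lies in $\Delta\in\cP_n$, then $|\Delta'|\le C\lambda^k|\Delta|$.
\item We have $(f^k)'\le C|f^k(I_n)|/|I_n|$ on $I_n$ for $0\le k\le q_{n+1}$, and $(f^{q_n})'\le C$ on the whole circle.
\end{enumerate}
\end{lemma}

We will use the following results of \cite[\S\S~3--5]{GY24}. The constants in them depend only on the real bounds and on the distortion estimates for $f$.

\begin{theorem}[N.~Goncharuk, M.~Yampolsky]\label{th-GY}
The map $f$ has a unique $(-1)$-measure $\mu$, and $\mu$ has no atoms. Put $w_n=\mu(I_n)\ell_n$. For $n\ge n_0$, we have $\mu(\Delta)|\Delta|\asymp w_n$ for long intervals $\Delta\in\cP_n$, and $\mu(\Delta)|\Delta|\le Cw_n$ for short ones.
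\end{theorem}

In particular, $\mu$ has full support and $w_{n+1}\le Cw_n$. Any interval $I_n(c_i)$ is covered by three consecutive intervals of $\cP_n$. Hence, up to a bounded factor, $w_n$ does not depend on the choice of the critical point.

Define a measure $\nu$ by $\nu(I)=\mu(f(I))$. Then \eqref{eq-def} reads $d\mu=f'\,d\nu$. Put $K_r=[-r,r]$.

\begin{lemma}\label{lem-reg}
For $n\ge n_0$ we have $\nu(I_n)\asymp w_n/\ell_n^3$, and $\nu(I_{n+k})\le C\lambda^k\nu(I_n)$ with some $\lambda<1$. Moreover, there are $\gamma_0,r_0>0$ such that for $0<r\le\varrho\le r_0$ and every interval $J\subset K_\varrho$,
\begin{equation}\label{eq-reg}
\min\left\{1,\frac{\nu(K_r)}{\nu(J)}\right\}\le C\left(\frac{\varrho}{|J|}\right)^{C}\left(\frac r\varrho\right)^{\gamma_0}.
\end{equation}
\end{lemma}

\begin{proof}
The first relation is Theorem~\ref{th-GY} for $\Delta=f(I_n)$. Since $f'\le C\ell_n^2$ on $I_n\cup I_{n+1}$, we also have
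\begin{equation}\label{eq-lower}
\nu(\Delta)\ge c\,w_j/\ell_n^3\qquad\text{for every long }\Delta\in\cP_j\text{ contained in }I_n\cup I_{n+1}.
\end{equation}
Taking $\Delta=f^{q_n}(I_{n+1})$, we get $\nu(I_n\setminus I_{n+2})\ge c\,\nu(I_{n+2})$. This gives the geometric decay.

Let $n$ and $m\ge n$ be the largest integers with $K_\varrho\subset I_n\cup I_{n+1}$ and $K_r\subset I_m\cup I_{m+1}$. Then $\ell_n\asymp\varrho$ and $\ell_m\asymp r$, so $\lambda^{m-n}\le C(r/\varrho)^{\gamma_0}$ for some $\gamma_0>0$. The interval $J$ contains a long interval of $\cP_{n+k}$ for some $k$ with $e^k\le C(\varrho/|J|)^C$. If $m\ge n+k$, then by \eqref{eq-lower}
$$\nu(K_r)\le C\lambda^{m-n-k}\,w_{n+k}/\ell_{n+k}^3\le C^{k+1}\lambda^{m-n}\,\nu(J).$$
If $m<n+k$, then $1\le\lambda^{-k}\lambda^{m-n}$. In both cases \eqref{eq-reg} follows.
\end{proof}

\section{An inequality for concave functionals}\label{sec-concave}

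This section involves no dynamics. For $a<b$, let $\phi_{a,b}(x)$ be equal to $(x-a)(b-x)$ on $[a,b]$ and to zero elsewhere. For $s\in[-1,1)$ put
$$A_s(x)=\phi_{s^3,1}(x^3),\qquad B_s(x)=x^2\phi_{s,1}(x),\qquad M_A(s)=\frac{9s^2}{(1-s^3)^2},\qquad M_B(s)=\frac1{(1-s)^2}.$$
With $Q(s)=1+3s+6s^2+3s^3+s^4$, the integrals of $A_s$ and $B_s$ are
$$\ma(s)=\tfrac3{28}(1-7s^3+7s^4-s^7)=\tfrac3{28}(1-s)^3Q(s),\qquad \mb(s)=\tfrac1{60}(1-s)^3(3+4s+3s^2).$$
The function $\mb$ is decreasing. We will need the primitives
$$P(t)=\int_t^1\mb=\frac{(1-t)^4(2+2t+t^2)}{120},\qquad \int_t^1P=\frac{(1-t)^5(10+8t+3t^2)}{2520},$$
$$F(t)=\int_{-1}^t(M_A-M_B)=\frac{1-t^2}{1+t+t^2}.$$
Note that $F\ge0$ and $F(\pm1)=0$.

\begin{definition}
A real function $\Phi$ on the set of all $A_s$ and $B_s$ is \emph{concave} if the following holds. Whenever $W$ belongs to this set and
\begin{equation}\label{eq-mix}
\frac{W(x)}{\int W}=\int\frac{B_t(x/y)}{|y|\,\mb(t)}\,d\pi(t,y)\qquad\text{for all }x\ne0,
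\end{equation}
where $\pi$ is a probability measure on $[-1,1)\times\{0<|y|\le1\}$, we have $\Phi(W)\ge\int\Phi(B_t)\,d\pi(t,y)$.
\end{definition}

\begin{theorem}\label{th-concave}
Let $\Phi$ be concave, and let $s\mapsto\Phi(B_s)$ be bounded and continuous. Then
$$[\Phi]:=\int_{-1}^1\bigl(\Phi(A_s)M_A(s)-\Phi(B_s)M_B(s)\bigr)\,ds\ge0,$$
provided that the integral converges absolutely.
\end{theorem}

Write $u(s)=\Phi(B_s)$ and $v(s)=\Phi(A_s)$. If $[a,b]\subset[-1,1]$, then $x^2\phi_{a,b}(x)=y^4B_t(x/y)$, where $y$ is the endpoint of larger modulus and $ty$ is the other one. We call $t$ the \emph{shape} of $\phi_{a,b}$. The \emph{mass} of a function $\varphi$ is $\int x^2\varphi\,dx$, so the mass of $\phi_{a,b}$ is $|y|^5\mb(t)$. Thus, if $W/x^2$ is a positive superposition of functions $\phi_{a,b}$, then $\Phi(W)$ is at least the average of $u$ over their shapes, weighted by mass.

\begin{lemma}\label{lem-monotone}
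The function $U(s)=\frac1{P(s)}\int_s^1u\,\mb$ satisfies $U\le u$ and is non-increasing.
\end{lemma}

\begin{proof}
Since $U'=(U-u)\mb/P$, it suffices to prove that $U(s)\le u(s)$ for $s\neq0$. We use the identity
\begin{equation}\label{eq-split}
\frac{1-s}2\,\phi_{s,1}=\int_s^1(\phi_{y,1}+\phi_{s,y})\,dy.
\end{equation}

Let $s_0<0$, and let $s$ be a point of minimum of $u$ on $[-1,s_0]$. In \eqref{eq-split}, the shapes $t>s$ occur with mass density $(1+s^6)\mb(t)$. Hence $u(s)\ge(1-p)u(s)+p\,U(s_0)$ for some $p\in(0,1]$, and $u(s_0)\ge u(s)\ge U(s_0)$.

Let $s>0$. Now the shapes in \eqref{eq-split} fill $[s,1)$, with mass density $k\mb$, where $k(t)=1+s^6t^{-7}$. Concavity and integration by parts give
$$\frac{(1-s)\mb(s)}2\,\bigl(U(s)-u(s)\bigr)\le\int_s^1|k'(t)|\,P(t)\bigl(U(t)-U(s)\bigr)\,dt.$$
Put $e=\max(U-u,0)$. As $P$ and $\mb$ decrease, $P(t)(U(t)-U(s))\le\mb(s)\int_s^1e$. Therefore $e(s)\le14s^{-2}\int_s^1e$, and $e=0$ on $(0,1)$ by Gronwall's inequality.
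\end{proof}

Next we decompose $A_s$. The two signs of $s$ are treated separately.

\begin{lemma}\label{lem-plus}
For $0<s<1$,
$$\ma(s)v(s)\ge\kappa(s)\mb(s)u(s)+\int_s^1u\,k_s\mb,\qquad \ma(s)=\kappa(s)\mb(s)+\int_s^1k_s\mb,$$
where $\kappa(s)=1+4s+7s^2-3s^3$, and $k_s\ge0$ satisfies $k_s'(t)\le30+6/t$.
\end{lemma}

\begin{proof}
We have $A_s/x^2=(\rho_1+\rho_2)\phi_{s,1}$, where
$$\rho_1=x^2+(1-3s^2)x,\qquad \rho_2=(s+3s^2)x+1+s+s^2+\frac{s+s^2}x+\frac{s^2}{x^2}.$$
Apply Taylor's formula with integral remainder to $(x-s)\rho_1$ at $s$, and to $(1-x)\rho_2$ at $1$. Since $\rho_1(s)+\rho_2(1)=\kappa(s)$, we get
$$\frac{A_s}{x^2}=\kappa(s)\phi_{s,1}+\int_s^1(6y+2-2s-6s^2)\phi_{y,1}\,dy+\int_s^1\bigl(2s(y^{-3}-1)+6s^2(y^{-4}-1)\bigr)\phi_{s,y}\,dy.$$
All coefficients are non-negative. The shapes in the two integrals have mass density $k_s\mb$, where
$$k_s(t)=6t+2-2s-6s^2+2s^4t^{-4}+6s^4t^{-3}-(2s^7+6s^8)t^{-7}.$$
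With $z=s/t\le1$, we find $k_s'(t)=6+(14z^7-8z^4)/t+42z^8-18z^4\le30+6/t$.
\end{proof}

\begin{lemma}\label{lem-minus}
For $s=-r\in(-1,0)$, there are numbers $m_1,m_2,m_3\ge0$ with sum $\ma(s)$, and a piecewise affine function $k_s\ge0$ with $\int_s^1k_s\mb=m_2$, such that
$$\ma(s)v(s)\ge m_1U(s)+\int_s^1u\,k_s\mb+m_3U(-1).$$
They satisfy
\begin{gather}
m_2\le\tfrac3{28}(1-r^3)\bigl(1+\tfrac12r^3+r^4\bigr),\qquad m_3\ge\tfrac{16}{105}\,r^4(7-r^3),\label{eq-masses}\\
\int_{(t,1)}P\,dk_s\le\tfrac1{20}(1-r^3)(1-t)^2\qquad\text{for }t\ge0.\label{eq-tail}
\end{gather}
\end{lemma}

\begin{proof}
On $[-r,1]$ we have $A_s/x^2=r^3h(x)+(1-r^3)(x-x^4)$, where $h(x)=x^{-2}-x^4$. We split this function as $\varphi_1+\varphi_2+\varphi_3$, and let $m_j$ be the mass of $\varphi_j$.

\emph{The first part.} Let $\psi_1=r^3h/(x+r)$ on $[r,1]$, and continue $\psi_1$ to $[-r,r]$ by its tangent line. On $[r,1]$ we have $h\ge0$, $h'<0$ and $2/(x+r)\ge1/x$, so
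$$(x+r)\psi_1''\ge r^3(h''-h'/x)=8r^3(x^{-4}-x^2)\ge0.$$
Put
$$\varphi_1=(x+r)\psi_1-r^3(1-r^3)\phi_{s,1}=r^3\left(\frac6{1+r}-1+r^3\right)\phi_{s,1}+\int_r^1\psi_1''(y)\phi_{s,y}\,dy.$$
All shapes here are at most $s$. By Lemma~\ref{lem-monotone}, this part contributes at least $m_1U(s)$.

\emph{The second part.} Let
$$\psi_2=x+x^2+x^3+(r-x)_+^2(e_0+e_1x),\qquad e_0=\frac{1-r^2-r^3}{4r},\quad e_1=\frac{1-2r-r^2}{4r}\ge-1.$$
Then $\psi_2(-r)=0$, $\psi_2'(-r)=-r^3$, and $2r\psi_2''(-r)=(1-r)^2+r(1-2r)^2$. On $[-r,r)$ the function $\psi_2''$ has slope $6(1+e_1)\ge0$, and on $(r,1]$ it equals $2+6x$. Hence $k_s:=(1-r^3)\psi_2''\ge0$. Put
$$\varphi_2=(1-r^3)\bigl((1-x)\psi_2+r^3\phi_{s,1}\bigr)=\int_s^1k_s(y)\phi_{y,1}\,dy.$$
This part contributes $\int_s^1 u\,k_s\mb$. The bound on $m_2$ follows from
$$\int_{-r}^1\psi_2''\,\mb=\frac3{28}+\frac{r^3}{20}+\frac{r^4}{10}-\frac{r^6(16-7r-9r^2)}{420}.$$
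The jump of $\psi_2''$ at $r$ is $(2r^3+3r^2-r-1)/(2r)\le3/2$. If $e_1>0$, then $r<1/2$, the jump is negative, and $6e_1r\le3/2$. So in all cases, for $t\ge0$,
$$\int_{(t,1)}P\,d\psi_2''\le6\int_t^1P+\frac32P(t)\le\left(\frac1{42}+\frac1{40}\right)(1-t)^2.$$
This proves \eqref{eq-tail}.

\emph{The third part.} The remainder $\varphi_3$ is zero on $[r,1]$. On $[-r,r]$ it is the sum of $r^3x^{-2}$ and a polynomial of degree at most four. It vanishes at $-r$ and has a double zero at $r$. Comparing the coefficients of $x^4$ and $x^3$, we obtain
$$\varphi_3=\left(\frac1{rx^2}+e_2\right)(r^2-x^2)^2+(1-r^3)\left(r+\frac{r^2}4\right)(x+r)(r-x)^2,\qquad e_2=(1-r^3)e_1-r^3\ge-1.$$
As a function of $x^2$, the first term has second derivative $2r^3x^{-6}+2e_2\ge0$. It is therefore a positive superposition of the functions $\phi_{-y,y}$, which have shape $-1$. The second term is a non-negative multiple of $\int_{-r}^r\phi_{-r,y}\,dy$, where the shapes fill $[-1,1)$ with mass density proportional to $\mb$. So this part contributes at least $m_3U(-1)$. Finally,
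\[m_3\ge\int_{-r}^r(r^{-1}-x^2)(r^2-x^2)^2\,dx=\tfrac{16}{105}\,r^4(7-r^3).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-concave}]
Adding a constant to $\Phi$ does not change $[\Phi]$, so we assume that $U(1^-)=0$. The function $\xi=-U'\ge0$ is integrable, and
$$U(s)=\int_s^1\xi,\qquad u=U+\frac P\mb\,\xi .$$
Consequently
$$\int_s^1u\,k_s\mb=U(s)\int_s^1k_s\mb-\int_s^1T_s\,\xi,\qquad\text{where}\quad T_s(t)=\int_t^1k_s\mb-P(t)k_s(t)=\int_{(t,1)}P\,dk_s$$
for almost every $t$. Set $\kappa(s)=0$ for $s<0$, and $m_3(s)=0$ for $s>0$. Then Lemmas~\ref{lem-plus} and~\ref{lem-minus} both take the form
$$\ma(s)v(s)\ge\kappa(s)P(s)\xi(s)+\int_s^1\bigl(\ma(s)-T_s\bigr)\xi+m_3(s)\int_{-1}^s\xi.$$
Multiply by $M_A/\ma$, subtract $uM_B$, and integrate in $s$. We get $[\Phi]\ge\int_{-1}^1S\xi$, where
$$S(t)=F(t)-\frac{P(t)}{\mb(t)}\left(M_B-\frac{\kappa\,\mb\,M_A}{\ma}\right)(t)-\int_{-1}^tT_s(t)\frac{M_A(s)}{\ma(s)}\,ds+\int_t^1\frac{m_3M_A}{\ma}.$$
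More precisely, we integrate over $s\le s_1$ and let $s_1\to1$. By \eqref{eq-b1} and \eqref{eq-b2} below, which remain valid over any smaller range of $s$, the values $t>s_1$ contribute at least $-C\int_{s_1}^1\xi$, and this tends to zero.

It remains to check that $S\ge0$. For $s=-r<0$ and $\sigma=r^3$, the measure $M_A\,ds$ becomes $3\,d\sigma/(1+\sigma)^2$, and $\ma=\frac3{28}(1+7r^3+7r^4+r^7)$. We will twice use the integral
\begin{equation}\label{eq-int}
\int_0^1\frac{1-\sigma}{1+7\sigma}\cdot\frac{3\,d\sigma}{(1+\sigma)^2}=\frac43\log2-\frac12<\frac37 .
\end{equation}

\emph{Case $t\le-1/2$.} Since $T_s\le m_2\le\ma-m_3$, we have
$$S(t)\ge\int_{-1}^0\frac{m_3M_A}\ma-\left(\int_{-1}^tM_B+\frac{PM_B}{\mb}(t)\right).$$
The expression in parentheses has derivative $P\cdot(M_B/\mb)'>0$, and equals $17/42<0.41$ at $t=-1/2$. For $r\ge1/7$,
$$8r(1+r^3)-(1+7r^3+7r^4+r^7)=(1-r)(7r^2+7r-1)+r^4(1-r^3)\ge0.$$
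By \eqref{eq-masses}, the first integral is thus at least
$$\frac8{15}\int_{1/343}^1\frac{\sigma(7-\sigma)}{(1+\sigma)^3}\,d\sigma\ge\frac8{15}\left(\frac32-\log2-10^{-4}\right)>0.43.$$

\emph{Case $-1/2<t<0$.} Here $F\ge1$. Also $PM_B/\mb\le1/3$, since this is equivalent to $t(4+5t+6t^2)\le0$. By \eqref{eq-masses}, $T_s/\ma\le m_2/\ma\le\frac32(1-\sigma)/(1+7\sigma)$. So \eqref{eq-int} gives $S\ge1-\frac13-\frac9{14}>0$.

\emph{Case $t>0$.} By \eqref{eq-tail} and \eqref{eq-int},
\begin{equation}\label{eq-b1}
\int_{-1}^0T_s(t)\frac{M_A}\ma\,ds\le\frac{(1-t)^2}5 .
\end{equation}
For $s>0$ we have $(1+s+s^2)^2\ge5s$ and $Q(s)\ge7s$, so $M_A/\ma\le\frac{12}5(1-s)^{-5}$. Further, $\int_0^t(1-s)^{-5}ds\le\min(t,\frac14)(1-t)^{-4}$, and $T_s(t)\le(30+6/t)\int_t^1P$ by Lemma~\ref{lem-plus}. The function
$$(30+6/t)\min(t,\tfrac14)(10+8t+3t^2)$$
increases on $(0,\frac14]$ and is convex on $[\frac14,1]$; its maximum is $189$, at $t=1$. Hence
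\begin{equation}\label{eq-b2}
\int_0^tT_s(t)\frac{M_A}\ma\,ds\le\frac{12}5\cdot\frac{189}{2520}\,(1-t)=\frac9{50}(1-t).
\end{equation}
Next, over the common denominator $5(1+t+t^2)^2Q(t)$,
$$M_B-\frac{\kappa\,\mb\,M_A}\ma=\frac{5+35t+119t^2+221t^3+203t^4+98t^5+5t^6}{5+25t+75t^2+130t^3+160t^4+130t^5+75t^6+25t^7+5t^8}\le\frac{17}{10},$$
as one sees by comparing the coefficients. Finally, $F\ge(1-t)(1-t/3)$ and $P/\mb\le(1-t)(4-t)/12$. Together these give
\[\frac{S(t)}{1-t}\ge1-\frac t3-\frac{17(4-t)}{120}-\frac9{50}-\frac{1-t}5=\frac4{75}+\frac t{120}>0.\qedhere\]
\end{proof}

As a first application, let $\Lambda(W)=\int W(x)\log\frac1{|x|}\,dx\big/\int W$. Relation \eqref{eq-mix} implies
\begin{equation}\label{eq-Lambda}
\Lambda(W)=\int\Bigl(\Lambda(B_t)+\log\frac1{|y|}\Bigr)d\pi(t,y).
\end{equation}
So $\Lambda$ is concave, and $\Lambda_0:=[\Lambda]\ge0$.

\section{The energy of a $(-1)$-measure}\label{sec-energy}

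The exponent in Theorem~\ref{th-measure} exceeds $4$ because of the following computation.

\begin{lemma}\label{lem-Gamma}
Let $\displaystyle\Gamma=\int_{-1}^1\left(M_A\log\frac{\ma(s)}{1-s^3}-M_B\log\frac{3\mb(s)}{1-s}\right)ds$. Then
$$\Gamma-2\log3=\pi\left(3\sqrt{\frac2{\sqrt7}-\frac34}-\frac1{2\sqrt5}\right)>0.$$
\end{lemma}

\begin{proof}
With $z=s+1/s$, the arguments of the logarithms are $s^2\Omega_A$ and $s^2\Omega_B$, where
$$\Omega_A=\frac{3(z-2)(z^2+3z+4)}{28(z+1)},\qquad \Omega_B=\frac{(z-2)(3z+4)}{20}.$$
The factor $s^2$ contributes $-2\,\mathrm{p.v.}\int_{-1}^1F(s)\,ds/s=2\log3$. The functions $Y_A=\frac32\cdot\frac{1+s^3}{1-s^3}$ and $Y_B=\frac12\cdot\frac{1+s}{1-s}$ are the primitives of $M_A$ and $M_B$ that vanish at $-1$. Since $Y_A-Y_B=F$ and $\Omega_A/\Omega_B=1+O((1-s)^2)$, integration by parts produces no boundary terms:
$$\Gamma-2\log3=\mathrm{p.v.}\int_{-1}^1\Xi,\qquad \Xi=Y_B\,d\log\Omega_B-Y_A\,d\log\Omega_A.$$
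The rational form $\Xi$ changes sign under $s\mapsto1/s$. On the extended real line it has only simple poles, at $0$ and $\infty$. So the last integral is half of the principal value over $\bbR$, and equals $-\pi\operatorname{Im}\sum\operatorname{Res}\Xi$, where the sum is over the upper half-plane. There are four poles to consider.

At the zero of $3z+4$, the residue is $Y_B=i/(2\sqrt5)$.

At the two zeros of $z^2+3z+4$, the residue is $-Y_A$. Here $s^3+s^{-3}=9\pm i\sqrt7$, so $(\frac23Y_A)^2=\frac32\mp\frac i{2\sqrt7}$. This number has modulus $4/\sqrt7$, hence $|\operatorname{Im}Y_A|=\frac32(2/\sqrt7-3/4)^{1/2}$. Moreover, $4\cos\arg s=|z+2|-|z-2|=\sqrt2-\sqrt{14}<-2$. Thus $\operatorname{Im}s^3>0$, and so $\operatorname{Im}Y_A>0$.

At $s=e^{2\pi i/3}$, use the coordinate $\zeta=\log s-2\pi i/3$. We have $Y_A=-1/\zeta+O(\zeta)$ and
$$\frac{d\log\Omega_A}{d\zeta}=-\frac1\zeta-\frac i{2\sqrt3}+i\sqrt3\left(\frac12-\frac13\right)+O(\zeta)=-\frac1\zeta+O(\zeta),$$
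so the residue is zero.

This proves the formula. Its right side is positive if and only if $18/\sqrt7>34/5$, that is, $8100>8092$.
\end{proof}

We now estimate the contribution of one critical point. Let $\nu$ be a finite atomless measure of full support on $K_{r_0}$ which satisfies \eqref{eq-reg}. For $s\in[-1,1)$ and $0<|b|\le r_0$ put
$$\omega_A(s,b)=\frac{|b|^3}{1-s^3}\int A_s(x/b)\,d\nu,\qquad \omega_B(s,b)=\frac{3|b|^3}{1-s}\int B_s(x/b)\,d\nu.$$
Both numbers are at most $|b|^3\nu(K_{|b|})$, and $\omega_B$ decreases in $s$. The ratio of $A_s/(1-s^3)$ to $3B_s/(1-s)$ is
$$\frac{(x^2+sx+s^2)(x^2+x+1)}{3x^2(1+s+s^2)}.$$
It is at least $1/16$, and equals $1$ at $x=s$ and at $x=1$. Hence, for any measure,
\begin{equation}\label{eq-ratio}
\omega_A\ge\omega_B/16,\qquad\text{and}\qquad\omega_A/\omega_B=1+O((1-s)^2)\quad\text{for }s\ge1/2.
\end{equation}
Fix $0<r<R<r_0$, and put $\lw=r^3\nu(K_r)$, $\uw=R^3\nu(K_R)$, $L=\log(\uw/\lw)$. Define the truncated logarithm
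\begin{equation}\label{eq-G}
G(w)=\min\{L,\max\{0,\log(w/\lw)\}\},
\end{equation}
and let $X(b)=\int_{-1}^1\bigl(G(\omega_A)M_A-G(\omega_B)M_B\bigr)ds$.

\begin{lemma}\label{lem-local}
With $C$ depending only on the constants in \eqref{eq-reg},
$$\int_{|b|<r_0}X(b)\,\frac{db}{|b|}\ge(2\Gamma+8\Lambda_0)\log\frac Rr-2\Lambda_0L-C.$$
\end{lemma}

\begin{proof}
For $\varrho\le|b|$ put $\Theta_\varrho(s,b)=\min\{1,|b|^3\nu(K_\varrho)/\omega_B(s,b)\}$. We have $\omega_B\ge c(1-s)|b|^3\nu(J)$ for the interval $J=b\cdot[1-\frac{1-s}4,1-\frac{1-s}8]$. So \eqref{eq-reg} gives $\Theta_\varrho\le C(1-s)^{-C}(\varrho/|b|)^{\gamma_0}$. Since $\Theta_\varrho\le1$, we may raise this bound to an arbitrarily small positive power. It follows that
\begin{equation}\label{eq-Theta}
\int_{\varrho<|b|<r_0}\int_{-1}^1\Theta_\varrho\,Z_\varrho\,ds\,\frac{db}{|b|}\le C,\qquad\text{where }Z_\varrho=1+\log\frac2{1-s}+\log\frac{|b|}\varrho .
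\end{equation}

\emph{Step 1: the scales outside $[r,R]$.} For $|b|\le r$ we have $X(b)=0$. For $|b|>R$ write
$$X(b)=\int_{-1}^1G(\omega_B)\,dF+\int_{-1}^1\bigl(G(\omega_A)-G(\omega_B)\bigr)M_A\,ds.$$
The first term equals $-\int F\,dG(\omega_B)\ge0$. The second integrand is at least $-C$ by \eqref{eq-ratio}. It is non-negative unless $\omega_A<\uw$, and in that case $\Theta_R\ge1/16$. By \eqref{eq-Theta}, these scales contribute at least $-C$.

\emph{Step 2: removing the truncation.} Put $D_0=\lw/r^4$ and $D_1=\uw/R^4$. Define a measure $\tilde\nu$ on $\bbR$ by
$$d\tilde\nu=D_0\,dx\ \text{ on }K_r,\qquad d\tilde\nu=d\nu+\lw\,x^{-4}dx\ \text{ on }K_R\setminus K_r,\qquad d\tilde\nu=D_1\,dx\ \text{ outside }K_R.$$
Let $\tilde\omega_A,\tilde\omega_B$ correspond to $\tilde\nu$, and let $\tilde X(b)=\int_{-1}^1(M_A\log\tilde\omega_A-M_B\log\tilde\omega_B)\,ds$. We claim that
\begin{equation}\label{eq-compare}
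\int_{r<|b|<R}|\tilde X-X|\,\frac{db}{|b|}\le C.
\end{equation}
In this range $\omega_A,\omega_B\le\uw$. Since $F(1)=0$, we have
$$\tilde X-X=\int_{-1}^1(d_AM_A-d_BM_B)\,ds,\qquad d_*=\log\frac{\tilde\omega_*}{\max(\omega_*,\lw)},\quad *\in\{A,B\}.$$
The total variation of $\tilde\nu-\nu$ on $K_R$ is at most $3\nu(K_r)$, and $d\tilde\nu\ge\lw\,b^{-4}dx$ on $K_{|b|}$. Thus
$$|\tilde\omega_*-\omega_*|\le3|b|^3\nu(K_r)=3\lw\,|b|^3/r^3,\qquad \tilde\omega_*\ge c(1-s)^2\lw .$$
It follows that $|d_*|\le CZ_r$. By \eqref{eq-ratio}, $|d_A-d_B|\le C(1-s)^2$ for $s\ge1/2$. As $M_A-M_B$ is bounded, we get $|d_AM_A-d_BM_B|\le CZ_r$ everywhere.

Now suppose that $|b|\ge2r$ and that $\Theta_r$ is less than a small constant. Then $\omega_*\ge\lw$ and $|d_*|\le C\Theta_r$. If in addition $s\ge1/2$, then only the term $\lw\,x^{-4}dx$ contributes to $\tilde\omega_*-\omega_*$, so $|d_*|\le C(1-s)^2\Theta_r$. We conclude that $|d_AM_A-d_BM_B|\le C\Theta_rZ_r$ whenever $|b|\ge2r$. Now \eqref{eq-compare} follows from \eqref{eq-Theta}.

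\emph{Step 3: the remaining scales for $\tilde\nu$.} For $|b|\le r$ we have $\tilde X=\Gamma$. For $R<|b|<2R$,
$$c\,\uw\min(1-s,|b|/R-1)^2\le\tilde\omega_*\le C\uw,$$
so $|\tilde X|\le C(1+\log\frac R{|b|-R})$ by \eqref{eq-ratio}. For $|b|\ge2R$, replace $\tilde\nu$ by $D_1\,dx$. This does not affect $\tilde\omega_*$ if $s\ge1/2$, and changes its logarithm by $O(R/|b|)$ otherwise. So $|\tilde X-\Gamma|\le CR/|b|$. Together with Steps 1 and 2, this gives
\begin{equation}\label{eq-reduced}
\int_{|b|<r_0}X\,\frac{db}{|b|}\ge2\Gamma\log\frac Rr+\int_\bbR(\tilde X-\Gamma)\,\frac{db}{|b|}-C.
\end{equation}

\emph{Step 4: concavity.} Let $D(b)=D_0$ for $|b|<R$, and $D(b)=D_1$ otherwise. Put
$$\langle W\rangle_b=\frac{\int W(x/b)\,d\tilde\nu}{|b|\int W},\qquad \Psi(W)=\int_\bbR\log\frac{\langle W\rangle_b}{D(b)}\,\frac{db}{|b|}.$$
The function $\Psi(B_s)$ is continuous. It is also bounded: on $r\le|b|\le2R$ the averages $\langle B_s\rangle_b$ are bounded away from zero, and their integrals in $b$ are bounded by Fubini's theorem, uniformly in $s$. By \eqref{eq-ratio}, the integral $[\Psi]$ converges absolutely. It equals $\int_\bbR(\tilde X-\Gamma)\,db/|b|$.

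If \eqref{eq-mix} holds, then $\langle W\rangle_b=\int\langle B_t\rangle_{yb}\,d\pi(t,y)$, and $\log|y|$ is $\pi$-integrable by \eqref{eq-Lambda}. Jensen's inequality and the substitution $b\mapsto b/y$ give
$$\Psi(W)\ge\int\left(\Psi(B_t)-2\log\frac{D_1}{D_0}\,\log\frac1{|y|}\right)d\pi(t,y).$$
By \eqref{eq-Lambda}, the functional $\Psi+2\log(D_1/D_0)\,\Lambda$ is concave. Theorem~\ref{th-concave} now shows that
$$[\Psi]\ge-2\Lambda_0\log\frac{D_1}{D_0}=-2\Lambda_0\left(L-4\log\frac Rr\right).$$
It remains to substitute this into \eqref{eq-reduced}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-measure}]
Write $f=g\circ\psi$, where $\psi$ is a $C^3$ circle diffeomorphism fixing the points $c_i$, and $g(x)=f(c_i)+(x-c_i)^3$ near each of the disjoint intervals $V_i=[c_i-r_0,c_i+r_0]$. In this proof we put $\nu(I)=\mu(g(I))$ and $d\mu_1=g'\,d\nu$. This $\nu$ is the image under $\psi$ of the measure from Lemma~\ref{lem-reg}. After decreasing $r_0$, it satisfies \eqref{eq-reg} at each $c_i$.

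By Lemmas~\ref{lem-real} and \ref{lem-reg}, $w_{j+k}\le C\lambda^kw_j$. So it suffices to consider $m\ge m_1$, for a fixed $m_1$ chosen below, and we may assume that $w_n<w_m$. Let $G$ be given by \eqref{eq-G} with $\lw=w_n$ and $\uw=w_m$. Define $r_i<R_i$ by
$$r_i^3\,\nu(c_i+K_{r_i})=\lw,\qquad R_i^3\,\nu(c_i+K_{R_i})=\uw .$$
Lemma~\ref{lem-reg} shows that $r_i\asymp|I_n(c_i)|$ and $R_i\asymp|I_m(c_i)|$.

Let $\mathcal X$ be the space of pairs of real numbers $a<b$, modulo integer translations. For a periodic measure $\sigma$ on $\bbR$, define its \emph{energy} by
$$E(\sigma)=\iint_{\mathcal X}G(\omega_\sigma(a,b))\frac{da\,db}{(b-a)^2},\qquad\omega_\sigma(a,b)=\int_a^b\frac{(x-a)(b-x)}{b-a}\,d\sigma(x).$$
It is finite, because $G(\omega_\sigma)$ vanishes near the diagonal. We compare $E(\mu)$ with $E(\mu_1)$ in two ways, changing variables by $\psi$ and by $g$.

Recall the classical formula for the distortion of the Liouville measure by a lift $h$ of a circle map:
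$$\cL_h:=\frac{h'(a)h'(b)}{(h(b)-h(a))^2}=\cL_{\id}+\partial_a\partial_bH,\qquad H(a,b)=\log\frac{h(b)-h(a)}{b-a}.$$
If $h$ is a $C^3$ diffeomorphism, then $\cL_h-\cL_{\id}$ is bounded, and
\begin{equation}\label{eq-zero}
\iint_{\mathcal X}(\cL_h-\cL_{\id})=\int_0^1\frac{h''}{2h'}=0.
\end{equation}
Integrating $\partial_a\partial_bH$ over $[a,x]\times[x,b]$, we also get, for $a<x<b$,
\begin{equation}\label{eq-cross}
\frac{(h(x)-h(a))(h(b)-h(x))}{(h(b)-h(a))\,h'(x)}=\frac{(x-a)(b-x)}{b-a}\bigl(1+O((b-a)^2)\bigr).
\end{equation}
Both local estimates also hold for $h=g$ on intervals at a definite distance from the critical points.

Let $\mathcal X_i\subset\mathcal X$ consist of the pairs with $[a,b]\subset V_i$, and let $\mathcal X'$ be the complement of their union. Then
\begin{equation}\label{eq-log3}
\iint_{\mathcal X'}(\cL_g-\cL_{\id})=-N\log3 .
\end{equation}
Indeed, modify $g$ strictly inside each $V_i$ to obtain a diffeomorphism $h$. This does not change the left side: for $b\notin V_i$, the integral of $\partial_a\partial_bH$ over $a\in V_i$ depends only on the values at the endpoints, and likewise with $a$ and $b$ interchanged. If $V_i=[x,y]$, then
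$$\iint_{\mathcal X_i}(\cL_h-\cL_{\id})=\tfrac12H(x,x)+\tfrac12H(y,y)-H(x,y)=\log3 .$$
So \eqref{eq-log3} follows from \eqref{eq-zero}.

Fix a small $\beta\in(0,r_0/2)$. If $b-a\ge\beta$, then the intervals $[a,b]$, $\psi([a,b])$ and $g([a,b])$ have length at least $c\beta^3$. By Lemma~\ref{lem-real} and Theorem~\ref{th-GY}, the values of $\omega_\mu$ and $\omega_{\mu_1}$ on these intervals are at least $c\,w_j$ for some $j=j(\beta)$. Choose $m_1$ so large that $\uw\le c\,w_j$ and $R_i<r_0$ for $m\ge m_1$. Then $G=L$ on all such intervals.

Write $G=L-(L-G)$. The constant $L$ is accounted for by \eqref{eq-zero} and \eqref{eq-log3}. The term $L-G$ is supported in $\{b-a<\beta\}$. There we use \eqref{eq-cross} and the fact that $G$ is $1$-Lipschitz in $\log w$. Since $d\mu_1(\psi(x))=d\mu(x)/\psi'(x)$, the change of variables by $\psi$ gives
$$E(\mu_1)-E(\mu)=O(\beta(L+1)).$$
In the same way, the change of variables by $g$ gives
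$$E(\mu)-E(\mu_1)=\sum_i\iint_{\mathcal X_i}\Bigl(G\bigl(\omega_\mu(g(a),g(b))\bigr)\cL_g-G\bigl(\omega_{\mu_1}(a,b)\bigr)\cL_{\id}\Bigr)-NL\log3+O(\beta(L+1)).$$
On $\mathcal X_i$, move $c_i$ to the origin, rename the endpoint of larger modulus $b$, and write the other one as $sb$. The two values of $\omega$ become $\omega_A(s,b)$ and $\omega_B(s,b)$. The two measures become $M_A\,ds\,db/|b|$ and $M_B\,ds\,db/|b|$. So the integral over $\mathcal X_i$ is the one in Lemma~\ref{lem-local}. Adding the last two formulas, we obtain
$$(2\Gamma+8\Lambda_0)\,\frac1N\sum_i\log\frac{R_i}{r_i}\le(\log3+2\Lambda_0+C\beta)\,L+C.$$
Here $C$ does not depend on $\beta$. Since $L=\log(w_m/w_n)$, the theorem follows for any $\eta$ with
$$0<\eta<\frac{2\Gamma-4\log3}{\log3+2\Lambda_0}.$$
The right side is positive, by Lemma~\ref{lem-Gamma} and because $\Lambda_0\ge0$.
\end{proof}

\section{Smoothness of irrational Arnold tongues at the critical line}\label{sec-tongues}

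From now on $f$ has a single critical point $0$. We may assume that $\eta\le1$.

\begin{proof}[Proof of Corollary~\ref{cor-delta}]
Let $x_k=(f+t_n)^k(0)$ and $z_k=f^{-k}(x_k)$. Then $f^{k}(z_{k})-f^{k}(z_{k-1})=t_n$. Thus the points $z_k$ move monotonically from $z_0=0$ to $z_{q_n}=f^{-q_n}(p_n)\in I_{n-1}$. By Lemma~\ref{lem-real},
$$|t_n|\le C\,|f^k(I_{n-1})|\,\frac{|z_k-z_{k-1}|}{\ell_{n-1}},\qquad\text{and hence}\qquad|t_n|\sum_{k=1}^{q_n}\frac1{|f^k(I_{n-1})|}\le C.$$
Each short interval of $\cP_{n-1}$ is comparable to an adjacent long one, and $|f^{q_n}(I_{n-1})|\le C\ell_{n-1}$. So Theorem~\ref{th-GY} gives
$$1=\sum_{\Delta\in\cP_{n-1}}\mu(\Delta)\le Cw_{n-1}\sum_{k=1}^{q_n}\frac1{|f^k(I_{n-1})|}.$$
Therefore $|t_n|\le Cw_{n-1}\le C\ell_n^{4+\eta}$, by Theorem~\ref{th-measure} with $m=n_0$.
\end{proof}

Now let $\theta\in(0,1)$ be irrational, and let $f=f_{\tau_0,0}$ be the map on the critical line with rotation number $\theta$. Fix $n>n_0$, and write $p/q=p_n/q_n$ and $g=f+t_n$. We regard $g$ as an entire map and as a self-map of $\bbC/\bbZ$. Its only singular values in $\bbC$ are the points of $g(\bbZ)$. Let $\mathbb D_\varrho=\{|z|<\varrho\}$.

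\begin{lemma}\label{lem-basin}
There is $\varrho\asymp\ell_n$ such that the disk $V=\{|z-g(0)|<10\varrho^3\}$ contains $g(\mathbb D_\varrho)$, and $g^{q-1}(V)\subset p+\mathbb D_{\varrho/4}$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $p/q<\theta$, so that $g<f$. The neighbors of $0$ in its periodic orbit under $g$ are
$$g^{q_{n-1}}(0)-p_{n-1}\le-\ell_{n-1}\qquad\text{and}\qquad g^{-q_{n-1}}(p_{n-1})\ge y:=f^{-q_{n-1}}(p_{n-1}).$$
The image of $[\ell_n,y]$ under $f^{q_{n-1}}-p_{n-1}$ contains $I_{n+1}$. So $y\ge(1+c)\ell_n$ by Lemma~\ref{lem-real}.

The inverse $\phi$ of the real map $g^{q-1}-p$ extends univalently to $(\bbC\setminus\bbR)\cup(-\ell_{n-1},y)$. Since $(f^q)'\le C$, there is $x\asymp\ell_n$ with
$$0<g^q(x)-p\le f^q(x)-p\le(1+c/2)\ell_n .$$
By the Koebe distortion theorem, $\ell_n^3\asymp g(x)-g(0)=\phi(g^q(x)-p)-\phi(0)\le C\ell_n\phi'(0)$. Let $\varrho$ be a small multiple of $\ell_n$. By the Koebe one-quarter theorem, $\phi(\mathbb D_{\varrho/4})$ contains the disk of radius $\ell_n^2\varrho/C\ge10\varrho^3$ around $g(0)$. The first inclusion holds because $g(z)-g(0)=\frac{2\pi^2}3z^3+O(z^5)$.
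\end{proof}

\begin{lemma}\label{lem-curve}
On the disk $|\eps|<c\,\ell_n^2/\log(2/\ell_n)$ there is a holomorphic function $a_n$, real for real $\eps$, with $a_n(0)=\tau_0+t_n$ and $|a_n|\le C$, which has the following properties.
\begin{enumerate}
\item All critical points of $f_{a_n(\eps),\eps}$ in $\bbC/\bbZ$ are attracted to a cycle of exact period $q_n$.
\item For real $\eps$, the rotation interval of $f_{a_n(\eps),\eps}$ is $\{p_n/q_n\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in $\bbC/\bbZ$. Let $\chi$ be a smooth radial cutoff function supported in $\mathbb D_\varrho$ and equal to $1$ on $\mathbb D_{\varrho/2}$, with $|\nabla\chi|\le C/\varrho$. For $|u|<c\varrho^2$ put
$$g_u(z)=g(z)-u\,\chi(z)\,\frac{\sin2\pi z}{2\pi}.$$
On the annulus $\mathbb D_\varrho\setminus\mathbb D_{\varrho/2}$ we have $|g'|\ge\varrho^2$. So $g_u$ is a local diffeomorphism there, with complex dilatation at most $1/2$. It is holomorphic elsewhere. Its critical points are $\pm z_u\in\mathbb D_{\varrho/4}$, where $1+u=1/\cos2\pi z_u$. Also $g_u(\mathbb D_\varrho)\subset V$.

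The sets $\mathbb D_\varrho,V,g(V),\dots,g^{q-2}(V)$ are disjoint, since $g^q$ attracts them to distinct fixed points. Hence $g_u^q(\mathbb D_\varrho)\subset\mathbb D_{\varrho/4}$, and every orbit of $g_u$ meets the annulus at most once. By the Schwarz lemma, $\mathbb D_\varrho$ is attracted to a cycle of period $q$. For real $u$, a real orbit of $g_u$ either enters $\mathbb D_\varrho$ or is an orbit of $g$. In both cases its rotation number is $p/q$.

Pull back the dilatation of $g_u$ from the annulus by the first entry map of $g$ to $\mathbb D_\varrho$, and extend it by zero. This gives a $g_u$-invariant Beltrami coefficient which depends holomorphically on $u$ and vanishes on $\mathbb D_{\varrho/2}\cup V$. Let $h_u\colon\bbC\to\bbC$ solve the Beltrami equation, with $h_u(0)=0$ and $h_u(z+1)=h_u(z)+1$. Then $h_0=\id$, and $\hat g_u=h_u\circ g_u\circ h_u^{-1}$ is entire.

By H\"older continuity of quasiconformal maps, $|\operatorname{Im}h_u^{-1}(z)|\le C(1+|\operatorname{Im}z|)$ and $|h_u^{\pm1}(z)|\le C(1+|z|)^C$. So the periodic function $\hat g_u(z)-z$ is $O(e^{C|\operatorname{Im}z|})$, and is a trigonometric polynomial. Like $g_u$, the map $\hat g_u$ has two critical points on the cylinder, counted with multiplicity, and has no limit at either end. Hence
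$$\hat g_u(z)=z+t(u)+b_+(u)e^{2\pi iz}+b_-(u)e^{-2\pi iz},\qquad b_+b_-\ne0.$$
Near $z=0$, this function is holomorphic in $(u,z)$, because $h_u$ is conformal on $\mathbb D_{\varrho/2}\cup V$. So its coefficients are holomorphic in $u$. They are uniformly bounded, by compactness of normalized quasiconformal maps. Moving the midpoint of the points $h_u(\pm z_u)$ to the origin turns $\hat g_u$ into $f_{t(u),\eps(u)}$, where
$$1+\eps(u)=1/\cos\pi\zeta_u,\qquad\zeta_u=h_u(z_u)-h_u(-z_u).$$
The function $\eps(u)$ is holomorphic, and the whole construction is real-symmetric.

It remains to invert $\eps(u)$. For $z\in\mathbb D_{\varrho/4}$, the holomorphic function $u\mapsto\log h_u'(z)$ vanishes at $0$. Its real part is at most $\log(C/\varrho)$ by the Cauchy estimate. The Borel--Carath\'eodory inequality gives $|h_u'-1|\le1/100$ on $\mathbb D_{\varrho/4}$ for $|u|\le c\varrho^2/\log(1/\varrho)$. For these $u$ we get $|\zeta_u-2z_u|\le|2z_u|/100$, and hence $|\eps(u)-u|\le|u|/10$. By Rouch\'e's theorem, $\eps(u)$ has a holomorphic inverse $u(\eps)$ on the disk of half this radius. Put $a_n(\eps)=t(u(\eps))$.
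\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Adding an integer to $\theta$ translates the tongue, so we keep the assumption $\theta\in(0,1)$. Put
$$\gamma=\frac{4+\eta}{2+\eta/4}\in(2,3),\qquad \rho_n=c\min_{n_0<k\le n}\ell_k^{2+\eta/4}.$$
By the real bounds, $\rho_n\asymp\ell_n^{2+\eta/4}$, $\rho_{n+1}\asymp\rho_n$, and $\rho_{n+k}\le C\lambda^k\rho_n$.

The function $d_n=a_{n+1}-a_n$ is holomorphic and bounded on a disk of radius comparable to $\ell_n^2/\log(2/\ell_n)$. It has no zeros, by Lemma~\ref{lem-curve}(1), since $q_{n+1}\ne q_n$. So $\log(C/|d_n|)$ is a positive harmonic function. By Corollary~\ref{cor-delta}, its value at $0$ is at least $(4+\eta)\log(1/\ell_n)-C$. By Harnack's inequality, its values for $|\eps|\le\rho_n$ are at least $1-C\rho_n\ell_n^{-2}\log(2/\ell_n)$ times the value at $0$. As $\ell_n^{\eta/4}\log^2(2/\ell_n)$ is bounded, we conclude that
\begin{equation}\label{eq-dn}
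|d_n(\eps)|\le C\ell_n^{4+\eta}\le C\rho_n^\gamma\qquad\text{for }|\eps|\le\rho_n .
\end{equation}

The Cauchy estimates give $|d_n^{(j)}(0)|\le C\rho_n^{\gamma-j}$ for $j\le2$. Since $\gamma>2$, the quadratic Taylor polynomials of $a_n$ at $0$ converge. Their limit $T(\eps)=\tau_0+\tau_1\eps+\tau_2\eps^2$ has bounded coefficients. If $\rho_{n+1}/2<|\eps|\le\rho_n/2$, then
\begin{equation}\label{eq-taylor}
|a_n(\eps)-T(\eps)|\le C|\eps|^3\Bigl(1+\sum_{n_0<k<n}\rho_k^{\gamma-3}\Bigr)+C\sum_{k\ge n}\sum_{j=0}^2\rho_k^{\gamma-j}|\eps|^j\le C|\eps|^\gamma.
\end{equation}
These ranges cover $0<|\eps|\le\eps_0$ with $\eps_0$ independent of $\theta$, because $\ell_{n_0}\ge1/C$.

Finally, both endpoints of the rotation interval of $f_{t,\eps}$ are non-decreasing in $t$, since they are the rotation numbers of the upper and lower monotone envelopes of this map \cite{Boy}. The number $\theta$ lies strictly between $p_n/q_n$ and $p_{n+1}/q_{n+1}$. By Lemma~\ref{lem-curve}(2), if $(t,\eps)\in\mathcal T_\theta$, then $t$ lies between $a_n(\eps)$ and $a_{n+1}(\eps)$. Now \eqref{eq-dn} and \eqref{eq-taylor} give $|t-T(\eps)|\le C|\eps|^\gamma$.
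\end{proof}

\end{document}
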